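\documentclass{amsart}
\usepackage{amssymb,mathrsfs,stmaryrd}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\nr}{\mathrm{nr}}
\newcommand{\rH}{\mathrm{H}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Char}{Char}
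\DeclareMathOperator{\Fr}{Frob}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\loc}{loc}
\DeclareMathOperator{\Pic}{Pic}

\begin{document}
\title[The anticyclotomic Main Conjecture at Eisenstein primes]{The anticyclotomic Main Conjecture at Eisenstein primes without Kolyvagin systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Keller and Yin proved the Main Conjecture for the Bertolini--Darmon--Prasanna $p$-adic $L$-function of a newform of weight $2r$, with $r$ odd, at a good ordinary Eisenstein prime $p>2$. We give a shorter proof, valid for all $r$. The Iwasawa invariants are read off from one determinant, with no choice of lattice and no case distinctions. The divisibility comes from a computation with $2\times2$ matrices and a patching argument, which replace the construction of a Kolyvagin system and the bounds derived from it.
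\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

\subsection{Statement of the main result}\label{setup}
Fix a newform $f=\sum a_nq^n\in S_{2r}(\Gamma_0(N))$, a prime $p\nmid 2N$, and an embedding $\overline\Q\subset\overline\Q_p$. Let $F/\Q_p$ be a finite extension containing the $a_n$, with ring of integers $\cO$ and uniformizer $\pi$. Let $V$ be the self-dual twist of the Galois representation of $f$ over $F$, and let $T\subset V$ be any $G_\Q$-stable lattice. We suppose that $p$ is \emph{ordinary} and \emph{Eisenstein} for $f$, so that $a_p\in\cO^\times$ and $T/\pi T$ is reducible.

Let $K$ be an imaginary quadratic field of odd discriminant $D_K\ne-3$ in which all primes dividing $Np$ split. Write $p=v\bar v$, with $v$ induced by the embedding. Let $\Gamma$ be the Galois group of the anticyclotomic $\Z_p$-extension. Put $\Lambda=\cO\llbracket\Gamma\rrbracket$ and $\Lambda^\nr=\cO^\nr\llbracket\Gamma\rrbracket$, where $\cO^\nr$ is the completed maximal unramified extension of $\cO$.\footnote{The ring $\Lambda\hat\otimes_{\Z_p}\Z_p^\nr$ used in \cite{KY} is a finite product of such rings, and one can argue in each factor.} With $\Psi\colon G_K\to\Lambda^\times$ the tautological character, set
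\[
M_f=\Hom_{\rm cts}\bigl(T\otimes\Lambda(\Psi^{-1}),\mu_{p^\infty}\bigr),\qquad
\fX_f=\ker\Bigl(\rH^1(K,M_f)\to\prod_{w\ne v}\rH^1(I_w,M_f)\Bigr)^{\vee}.
\]
Thus $M_f\simeq T\otimes\Lambda^\vee$, and $\fX_f$ is the Pontryagin dual of the unramified Selmer group. Let $\cL_f\in\Lambda^\nr$ be the Bertolini--Darmon--Prasanna $p$-adic $L$-function, recalled in \S\ref{Lfunctions}.

\begin{maintheorem}\label{main}
The $\Lambda$-module $\fX_f$ is torsion, and
\[
\Char(\fX_f)\Lambda^\nr=(\cL_f).
\]
\end{maintheorem}

For odd $r$ this is the first main theorem of Keller and Yin \cite{KY}, called (IMC2) there. Our proof does not see the parity of $r$. It applies, for instance, to Ramanujan's $\Delta$ at $p=691$.

Keller and Yin deduce from this theorem the Heegner point Main Conjecture, a $p$-converse theorem, the $p$-part of the BSD formula and a multiplicative analogue. We do not revisit those deductions.

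\subsection{Method of proof and outline of the paper}
Like the earlier proofs, ours shows that one side divides the other and that both have the same Iwasawa invariants.

In Section~\ref{algebraic} we express $\Char(\fX_f)$ as the determinant $D$ of a Selmer complex. This complex is a square matrix whatever the residual representation is, and its reduction modulo $\pi$ is exact in the representation. That gives the algebraic invariants. In Section~\ref{analytic} the congruence between $f$ and an Eisenstein series gives the same analytic invariants.

Section~\ref{proof} proves that $D$ divides $\cL_f$, in three steps.
\begin{enumerate}
\item Suppose that the strict Selmer group vanishes at some character. Near that character, global reciprocity forces localization at $v$ to be a scalar $u$ times an invertible $2\times 2$ matrix. So $D$ is $u^2$ up to a unit, and $u$ divides the localization of every global class, including the Heegner class. This gives the divisibility at that character.
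\item Near any nontrivial character, we add variables coming from ring class characters ramified at auxiliary primes. A first-order computation shows that the locus where step (1) does not apply can be given codimension at least two. Such a locus does not affect divisibility.
\item The trivial character follows from the others by a congruence.
\end{enumerate}

Besides standard facts on Galois cohomology and modular forms, we quote three theorems: Theorem~\ref{characters} (Katz, Rubin, Hida), Theorem~\ref{Kriz} (Katz, Kriz) and Theorem~\ref{ERL} (Castella--Hsieh). All three are also inputs to \cite{KY}. We use the last one for ring class characters of tame conductor, and for a single such character at a time. No result of \cite{KY} is used, nor any earlier bound for a Selmer group of $f$.

\subsection{Relation to previous works}
The strategy of comparing Iwasawa invariants is due to Greenberg and Vatsal \cite{GV}. Castella, Grossi, Lee and Skinner \cite{CGLS} adapted it to the present setting for elliptic curves whose residual characters are nontrivial on a decomposition group at $p$. Our Section~\ref{analytic} follows them and Kriz \cite{Kriz}. The local restriction was removed in \cite[\S1]{KY} by choosing a special lattice and studying finite submodules case by case. Our Section~\ref{algebraic} replaces that analysis by a routine use of Nekov\'a\v r's formalism \cite{Nek}.

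The larger saving is in the divisibility. In \cite[\S3]{KY} it rests on a modification of the Kolyvagin system of \cite{LV}, and on the versions of Howard's argument \cite{How} with error terms in \cite[\S3]{CGLS} and \cite[\S6]{CGS}. See \cite{KO} for another divisibility in higher weight. We need no derivative classes, congruence relations, Cassels--Tate pairings or error estimates, and we do not pass through the Heegner point Main Conjecture.

Step (2) has several antecedents. The limit process is Taylor--Wiles patching \cite{TW}, which has been applied to Kolyvagin systems in \cite{Swe,UK}. The first-order term is a tame height pairing in the spirit of \cite{MT} and \cite[Chapter~11]{Nek}. Split auxiliary primes are a feature of the anticyclotomic Euler systems of Jetchev, Nekov\'a\v r and Skinner.

The closest method is that of Xu \cite{Xu}. He bounds cyclotomic $\mu$-invariants of residually irreducible representations by making a tame Bockstein matrix generic, through cochains evaluated at Frobenius elements, and then taking maximal minors. He credits the technique to Fan and Wan and to a manuscript of OpenAI, which we know only through \cite[\S1.7]{Xu}. Here we work at the height one primes not containing $p$, and only anticyclotomic directions are available. What we add is the treatment of that situation and its combination with steps (1) and (3).

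\subsection{Notation}
We enlarge $F$ whenever convenient. The symbol $\doteq$ means equality up to a unit. Identify $\Lambda$ with $\cO\llbracket X\rrbracket$. For $P\in\Lambda^\nr$, let $\lambda(P)\le\infty$ be the $X$-adic valuation of $P$ modulo $\pi$, and let $\ord_\alpha P$ be the order of vanishing at a character $\alpha$ of $\Gamma$.

We write $\chi$ for the cyclotomic character, $\tau$ for a complex conjugation, and $g^\tau=\tau g\tau$. Frobenius elements are arithmetic. So $\Fr_\ell$ has trace $\ell^{1-r}a_\ell$ on $V$, and there is a perfect alternating $G_\Q$-equivariant pairing $\langle\ ,\ \rangle\colon T\times T\to\cO(1)$. We fix a basis of $\Z_p(1)$. Let $V^+\subset V$ be the $G_{\Q_p}$-stable line whose quotient $V^-$ is an unramified twist of $\chi^{1-r}$.

Let $h$ be the class number of $K$, let $K[c]$ be the ring class field of conductor $c$, and put $\cG_c=\Gal(K[cp^\infty]/K)$. Recall that a split prime $w\nmid p$ has nontrivial Frobenius in $\Gamma$. By a \emph{twist} we mean a ring class character $\nu$ of $p$-power order whose conductor is a product of split primes not dividing $Np$. The trivial character is a twist.

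\section{Algebraic side}\label{algebraic}

\subsection{Local cohomology groups at $p$}

\begin{lemma}\label{local}
Let $w\mid p$. Some $g\in G_{K_w}$ is trivial in $\Gamma$ and has no root of unity as an eigenvalue on $V$. Consequently $\rH^0(K_w,M_f)$ is finite, and for every character $\xi$ of a group $\cG_c$,
\[
\rH^0(K_w,V^\pm\otimes\xi)=0,\qquad \rH^2(K_w,V\otimes\xi)=0,\qquad \dim\rH^1(K_w,V\otimes\xi)=2.
\]
\end{lemma}

\begin{proof}
By conjugation we may take $w=v$. Write $v^h=(\varpi)$, and let $g$ lift the local Artin symbol of $\varpi/\bar\varpi=p^h\bar\varpi^{-2}\in K_v^\times$. Modulo the principal idele $\varpi$, this is a unit idele whose component at $p$ lies in the diagonal $\Z_p^\times$. Hence $g$ is trivial in $\Gamma$ and has finite order in $\cG_c$.

If $u_p$ is the unit root of the Hecke polynomial at $p$, the eigenvalues of $g$ on $V^-$ and $V^+$ are $u_p^h\bar\varpi^{2-2r}$ and $u_p^{-h}\bar\varpi^{2r}$. Both have complex absolute value $p^{h/2}$. This proves the assertions on $g$ and on $\rH^0$. The others follow from local duality and the Euler characteristic formula.
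\end{proof}

\subsection{Selmer complexes}
Let $S$ be a finite set of split primes of $K$ containing $v$ and $\bar v$. Put $S'=S\setminus\{v,\bar v\}$, and let $G_S$ be the Galois group of the maximal extension of $K$ unramified outside $S$. Let $U$ be a finite free $\cO$-module with a continuous action of $G_S$. Let $R$ be a complete Noetherian local $\cO$-algebra with finite residue field, equipped with a character $\Psi_R\colon G_S\to R^\times$. Put $U_R=U\otimes R(\Psi_R^{-1})$. The first examples are $R=\Lambda$ and the Iwasawa algebra $\Lambda_2$ of the $\Z_p^2$-extension $\widetilde K/K$, with their tautological characters.

Let $\Sigma\subset\{v,\bar v\}$, and let $Q\subset S'$ contain the primes of $S'$ at which $\Psi_R$ ramifies. We write $C^Q_\Sigma(U,R)$ for the Selmer complex \cite[\S6.1]{Nek} of $U_R$ with the following local conditions:
\begin{itemize}
\item zero at $w\in\Sigma$;
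\item the unramified condition $\mathrm{R}\Gamma(G_{K_w}/I_w,(U^{I_w})_R)$ at $w\in S'\setminus Q$;
\item no condition at the other primes of $S$.
\end{itemize}
It is perfect, lies in degrees $0$ to $3$, commutes with derived base change in $R$, and does not change when $S$ is enlarged. We omit $Q$ when it is empty.

\begin{lemma}\label{square}
If $v\in\Sigma$, the minimal free model of $C^Q_\Sigma(U,R)$ is zero in degree $0$. For $\Sigma=\{v\}$ it has the form $[R^a\to R^a]$, in degrees $1$ and $2$.
\end{lemma}

\begin{proof}
The ranks in the minimal model are the dimensions of the cohomology over the residue field. So we may assume that $R$ is a finite field. Then $\rH^0=0$, because global invariants inject into the invariants at $v$ and $(U^{I_w})_R$ injects into $U_R$.

Let $\Sigma=\{v\}$. By Poitou--Tate duality, $\rH^2(G_S,U_R)$ surjects onto $\bigoplus_{w\in S\setminus\{\bar v\}}\rH^2(K_w,U_R)$, so $\rH^3=0$. The global Euler characteristic and the local one at $v$ both equal $-\operatorname{rank}U$, and the primes of $S'$ contribute zero. Hence $\dim\rH^1=\dim\rH^2$.
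\end{proof}

Let $D^Q(U,R)\in R$ be the determinant of this square matrix. It is defined up to a unit and commutes with base change.

If $R$ is flat over $\cO$ and $w\in S'\setminus Q$, the cone of $C^Q_\Sigma\to C_\Sigma^{Q\cup\{w\}}$ is
\begin{equation}\label{cone}
\bigl[(U_{I_w}(-1))_R\xrightarrow{\ \Fr_w-1\ }(U_{I_w}(-1))_R\bigr]\qquad\text{in degrees $1$ and $2$}.
\end{equation}
Now let $R$ be $\Lambda$ or $\Lambda_2$, and let $w\mid\ell$. Since $\Fr_w\neq1$ in $\Gamma$, the map \eqref{cone} is injective. The characteristic ideal of its cokernel is generated by
\[
P_w(U)=\det\bigl(1-\ell^{-1}\Psi_R(\Fr_w)^{-1}\Fr_w\mid U_{I_w}[1/p]\bigr),
\]
which is nonzero modulo $\pi$. Therefore
\begin{equation}\label{euler}
D^Q(U,R)\doteq D(U,R)\prod_{w\in Q}P_w(U).
\end{equation}

\begin{lemma}\label{char}
Let $R$ be $\Lambda$ or $\Lambda_2$, and put $A=\Hom_{\rm cts}(U_R,\mu_{p^\infty})$. Let $\fX$ be the dual of the group of classes in $\rH^1(K,A)$ unramified outside $v$. Assume that $\rH^0(K_{\bar v},A)^\vee$ is pseudo-null. Then $\fX$ is torsion if and only if $D(U,R)\ne0$, and in that case $\Char(\fX)=(D(U,R))$.
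\end{lemma}

\begin{proof}
Let $\fX'$ be the dual of the group of classes in $\rH^1(G_S,A)$ that are locally trivial at $S\setminus\{v\}$. Poitou--Tate duality gives an exact sequence
\[
0\to\fX'\to\rH^2\bigl(C_v^{S'}(U,R)\bigr)\to\bigoplus_{w\in S\setminus\{v\}}\rH^0(K_w,A)^\vee\to\rH^0(K,A)^\vee\to0 .
\]
The modules $\rH^1_\nr(K_w,A)^\vee$ and $\rH^0(K_w,A)^\vee$ are the kernel and cokernel of $\Fr_w-1$ on $U_R(-1)_{I_w}$. For $w\in S'$ this is the map \eqref{cone}. For $w=\bar v$ it is an endomorphism of a torsion module with pseudo-null cokernel, so its kernel is pseudo-null too. Hence $\fX\to\fX'$ is a pseudo-isomorphism. The last term of the sequence is pseudo-null, being a quotient of $\rH^0(K_{\bar v},A)^\vee$. Now apply \eqref{euler} with $Q=S'$.
\end{proof}

\subsection{Selmer groups of characters}
Since $f$ is ordinary, the constituents of $T/\pi T$ are the reductions of
\[
\phi=\phi_0\chi^r\qquad\text{and}\qquad\psi=\phi_0^{-1}\chi^{1-r},
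\]
where $\phi_0$ is a Dirichlet character of order prime to $p$. Its conductor $N_0$ is divisible only by primes dividing $N$.

Consider Katz's measure on the ray class group of $K$ modulo $N_0p^\infty$ attached to $v$. We normalize it as in \cite[II.4.14]{dS}, so that the integral of a Hecke character $\varepsilon$ interpolates $L(\varepsilon^{-1},0)$. For $\theta\in\{\phi,\psi\}$, let $\widetilde\cL_\theta\in\Lambda_2^\nr$ be its image under $\theta\Psi_{\Lambda_2}$, and let $\cL_\theta$ be the image of $\widetilde\cL_\theta$ in $\Lambda^\nr$.

\begin{theorem}[Katz, Rubin, Hida]\label{characters}
Let $\theta\in\{\phi,\psi\}$.
\begin{enumerate}
\item The dual of the group of classes in $\rH^1(\widetilde K,(F/\cO)(\theta))$ unramified outside $v$ is $\Lambda_2$-torsion, and $\widetilde\cL_\theta$ generates its characteristic ideal in $\Lambda_2^\nr$.
\item $\lambda(\cL_\theta)<\infty$.
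\item $\cL_\phi\doteq\cL_\psi$.
\end{enumerate}
\end{theorem}

Part (1) is a Tate twist of the two-variable Main Conjecture \cite{Ru91,Ru94}, in the form stated in \cite[Theorem~3.3.1]{BCG}. Part (2) is the vanishing of the $\mu$-invariant \cite{Hida}. Part (3) is the functional equation \cite[II.6.4]{dS}.

\subsection{Comparison I: Algebraic Iwasawa invariants}

\begin{proposition}\label{alginv}
Let $\nu$ be a twist of conductor $c$, let $U=T\otimes\nu^{-1}$, and put $D_\nu=D(U,\Lambda)$. Then
\[
\lambda(D_\nu)+\sum_{w\mid Nc}\lambda(P_w(U))=2\lambda(\cL_\phi)+\sum_{w\mid Nc}\lambda\bigl(P_w(\phi)P_w(\psi)\bigr)<\infty .
\]
Moreover, $\fX_f$ is torsion and $\Char(\fX_f)=(D_{\mathbf 1})$.
\end{proposition}

\begin{proof}
Let $S$ consist of the primes dividing $Npc$. The decomposition group of $\bar v$ is open in $\Gal(\widetilde K/K)$, so Lemma~\ref{char} applies to $\cO(\psi)$ over $\Lambda_2$. Since $\chi\psi^{-1}=\phi$, Shapiro's lemma and Theorem~\ref{characters} give $D(\psi,\Lambda_2)\doteq\widetilde\cL_\phi$. By base change, $D(\psi,\Lambda)\doteq\cL_\phi$. In the same way $D(\phi,\Lambda)\doteq\cL_\psi\doteq\cL_\phi$.

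The complex $C_v^{S'}(U,\Lambda/\pi)$ involves no unramified conditions. It is therefore an exact functor of $U/\pi U=T/\pi T$. Determinants are multiplicative in exact triangles, so
\[
D^{S'}(U,\Lambda)\doteq D^{S'}(\phi,\Lambda)\,D^{S'}(\psi,\Lambda)\qquad\text{in }\Lambda/\pi .
\]
With \eqref{euler} this is the stated formula. The last assertion follows from Lemmas~\ref{local} and~\ref{char}.
\end{proof}

\section{Analytic side}\label{analytic}

\subsection{$p$-adic $L$-functions}\label{Lfunctions}
We recall the construction of \cite[\S5]{BDP} and \cite[\S3]{CH}, ignoring unit factors. Fix an ideal $\fN$ with $\cO_K/\fN\simeq\Z/N$. Let $g=\sum b_nq^n$ be a $p$-adic modular form over $\cO$ of weight $2r$ and level $\Gamma_0(N^j)$, for some $j\geq1$. For a character $\kappa$ of $\Z_p^\times$, the series
\[
g_\kappa=\sum_{p\nmid n}\kappa(n)n^{-r}b_nq^n
\]
is a $p$-adic modular form of weight $\kappa^2$, and $\kappa\mapsto g_\kappa$ is an integral measure.

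Let $c$ be prime to $Np$, and let $\cO_c\subset K$ be the order of conductor $c$. Let $x_c$ be an elliptic curve with complex multiplication by $\cO_c$, together with its $\fN^j$-torsion and a trivialization of its formal group. For an ideal $\fa\subset\cO_c$ prime to $Npc$, let $\sigma_\fa\in\cG_c$ be its Artin symbol, and let $\fa*x_c$ be the quotient of $x_c$ by its $\fa$-torsion. A character $\xi$ of $\cG_c$ determines $\kappa$ by $\xi(\sigma_{(a)})=\kappa(a/\bar a)$. The formula
\begin{equation}\label{toric}
\sL_{g,c}(\xi)=\sum_{[\fa]\in\Pic(\cO_c)}\xi(\sigma_\fa)^{-1}\kappa(\mathrm N\fa)^{-1}g_\kappa(\fa*x_c)
\end{equation}
defines an element $\sL_{g,c}\in\cO^\nr\llbracket\cG_c\rrbracket$, which is $\cO$-linear in $g$. Changing $x_c$ multiplies it by an element of $\cG_c$.

Write $\sL_g\in\Lambda^\nr$ for the image of $\sL_{g,1}$. For a twist $\nu$ of conductor $c$, write $L_\nu\in\Lambda^\nr$ for the image of $\sL_{f,c}$ under $\nu\Psi$. The function in Theorem~\ref{main} is, by its construction,
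\[
\cL_f\doteq\sL_f^2=L_{\mathbf 1}^2 .
\]

\begin{lemma}\label{hecke}
Let $\ell=w\bar w$ be a split prime.
\begin{enumerate}
\item If $w\mid\fN$, then $\sL_{g(q^\ell)}=\ell^{-r}\Psi(\Fr_w)\,\sL_g$.
\item If $\ell\nmid Npc$, the image of $\sL_{f,c\ell}$ in $\cO^\nr\llbracket\cG_c\rrbracket$ is $(\ell^{1-r}a_\ell-\Fr_w-\Fr_{\bar w})\sL_{f,c}$, up to a unit.
\end{enumerate}
\end{lemma}

\begin{proof}
Replacing each point $\fa*x_c$ in \eqref{toric} by $w\fa*x_c$ multiplies the sum by $\kappa(\ell)\xi(\Fr_w)$. Part (1) follows, since the value of $(g(q^\ell))_\kappa$ at $\fa*x_1$ is $\ell^{-r}\kappa(\ell)^{-1}g_\kappa(w\fa*x_1)$.

For (2), the $T_\ell$-eigenvalue of $f_\kappa$ is $\kappa(\ell)\ell^{-r}a_\ell$. So the sum of $f_\kappa$ over the $\ell+1$ quotients of degree $\ell$ of $\fa*x_c$ equals $\kappa(\ell)\ell^{1-r}a_\ell f_\kappa(\fa*x_c)$. Two of these quotients are $w\fa*x_c$ and $\bar w\fa*x_c$. As $\cO_K^\times=\{\pm1\}$, the other $\ell-1$ are the points of conductor $c\ell$ indexed by the classes above $[\fa]$. Now sum over $[\fa]$.
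\end{proof}

\begin{theorem}[Katz, Kriz]\label{Kriz}
Let $G$ be the Eisenstein series of weight $2r$ and level $N_0^2$ whose $n$-th coefficient, for $n\geq1$, is $\sum_{ab=n}\phi_0^{-1}(a)\phi_0(b)b^{2r-1}$, viewed as a $p$-adic modular form. Then $\sL_G\doteq\cL_\phi$.
\end{theorem}

This is the evaluation of Eisenstein series at CM points in \cite[Proposition~37]{Kriz}; see also the proof of \cite[Theorem~2.2.1]{CGLS}. The constant term of $G$ does not enter \eqref{toric}.

\begin{theorem}[Castella--Hsieh]\label{ERL}
Let $\nu$ be a twist of conductor $c$, and let $S$ be the set of primes dividing $Npc$. Put $U=T\otimes\nu^{-1}$ and $U^+=(T\cap V^+)\otimes\nu^{-1}$. There are a class $\mathbf z_\nu\in\rH^1(G_S,U_\Lambda)[1/p]$ with $\loc_v\mathbf z_\nu\in\rH^1(K_v,U^+_\Lambda)[1/p]$ and a $\Lambda$-linear map
\[
\mathrm{Log}\colon\rH^1(K_v,U^+_\Lambda)[1/p]\to\Lambda^\nr[1/p]\qquad\text{with}\qquad\mathrm{Log}(\loc_v\mathbf z_\nu)=L_\nu .
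\]
\end{theorem}

\begin{remark}
This is the explicit reciprocity law \cite[Theorem~5.7]{CH}. One applies it to $\nu\psi_0$, with $\psi_0$ an unramified anticyclotomic Hecke character of type $(r,-r)$, and twists back by $\psi_0^{-1}$. As in \cite{CGLS,KY}, we use it without the standing assumption $p\nmid(2r-1)!\,\varphi(N)$ of \cite{CH}. That assumption makes the projectors defining generalized Heegner cycles $p$-integral. Their denominators do not depend on the conductor, and we have inverted $p$. When $N\le4$ one adds auxiliary level at a split prime, which does not change \eqref{toric}.
\end{remark}

\subsection{Comparison II: Analytic Iwasawa invariants}

\begin{proposition}\label{aninv}
One has $\lambda(\cL_f)=\lambda(D_{\mathbf 1})<\infty$.
\end{proposition}

\begin{proof}
Remove from $f$ and $G$ all terms $q^n$ with $(n,Np)>1$. The resulting forms are congruent modulo $\pi$. By the $q$-expansion principle, so are their measures \eqref{toric}. By Lemma~\ref{hecke}(1), removing the terms divisible by a prime $\ell\mid N$ multiplies the measure by the Euler factor at the prime of $\overline\fN$ above $\ell$. Thus
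\[
\sL_f\prod_{w\mid\overline\fN}P_w(T)\equiv\sL_G\prod_{w\mid\overline\fN}P_w(\phi)P_w(\psi)\pmod\pi .
\]
For a representation of $G_\Q$, inversion on $\Gamma$ exchanges $P_w$ and $P_{\bar w}$, so they have the same $\lambda$. Apply $2\lambda$ to the congruence, use Theorem~\ref{Kriz}, and compare with Proposition~\ref{alginv}.
\end{proof}

\section{Proof of the Iwasawa Main Conjecture}\label{proof}

In this section $\nu$ is a twist of conductor $c$, $U=T\otimes\nu^{-1}$, and $S$ is the set of primes dividing $Npc$. For a character $\alpha$ of $\Gamma$, put
\[
\xi=\nu\alpha,\qquad W=V\otimes\xi^{-1},\qquad W'=V\otimes\xi\simeq W^*(1).
\]
Let $\cS(\xi)\subset\rH^1(K,W)$ be the space of classes unramified outside $p$. The \emph{strict Selmer group} $\cS_0(\xi)\subset\cS(\xi)$ consists of those that are trivial at $v$ and $\bar v$. By Lemma~\ref{local}, these spaces are the groups $\rH^1$ of the fibres at $\alpha$ of $C_\emptyset(U,\Lambda)$ and $C_{v,\bar v}(U,\Lambda)$, respectively.

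For a cocycle $x$, put $(\tau x)(g)=\tau x(g^\tau)$, where $\tau$ acts through $V$. This operation inverts the twisting character and exchanges $v$ and $\bar v$. It respects cup products and local invariants. By Poitou--Tate duality, the images of $\cS(\xi)$ and $\cS(\xi^{-1})=\tau\cS(\xi)$ in the cohomology at the primes above $p$ are exact annihilators of each other. These images have equal dimension and lie in spaces of dimension $4$. Hence
\begin{equation}\label{codim}
\dim\cS(\xi)=\dim\cS_0(\xi)+2 .
\end{equation}

\subsection{Characters with trivial strict Selmer group}

\begin{proposition}\label{easy}
If $\cS_0(\nu\alpha)=0$, then $\ord_\alpha D_\nu\le2\ord_\alpha L_\nu$.
\end{proposition}

\begin{proof}
We work over the discrete valuation ring $\Lambda_\alpha$ obtained by localizing $\Lambda$ at $\ker\alpha$. By Lemma~\ref{local}, for $w\mid p$ the complex $\mathrm R\Gamma(K_w,U_\Lambda)$ becomes a free module $H_w$ of rank $2$ in degree $1$. The triangle $C_v\to C_\emptyset\to H_v[-1]$ shows that $C_\emptyset(U,\Lambda)$ becomes $[\Lambda_\alpha^{a+2}\to\Lambda_\alpha^a]$. Over the residue field the kernel is $\cS(\xi)$, of dimension $2$. So the differential is surjective, and its kernel $H$ is free of rank $2$. It follows that $D_\nu\doteq\det(\loc_v\colon H\to H_v)$. By the injectivity of \eqref{cone}, $H$ is the localization of $\rH^1(G_S,U_\Lambda)$.

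Local duality gives a perfect pairing $[x,y]=\inv_v(x\cup\tau y)$ on $H_v\times H_{\bar v}$. The cup product is symmetric on $\rH^1$, because $\langle\ ,\ \rangle$ is alternating. For $x,y\in H$ we thus have
\[
\inv_{\bar v}(x\cup\tau y)=\inv_v(\tau x\cup y)=[y,x].
\]
The invariants away from $p$ vanish, as the classes are unramified there. Global reciprocity now says that $[\ ,\ ]$ is alternating on $H$.

Choose dual bases of $H_v$ and $H_{\bar v}$, and let $Y,Y'$ be the matrices of $\loc_v,\loc_{\bar v}$. Put $J=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. We have shown that $Y^tY'$ is a multiple of $J$. So is $Y^tJY=\det(Y)J$, and $\det Y\ne0$. Hence $Y'=\beta JY$ for some $\beta$ in the fraction field.

By hypothesis, $(Y,Y')$ is injective over the residue field. If $\beta\in\Lambda_\alpha$, then $Y$ is invertible and $\ord_\alpha D_\nu=0$. Otherwise $u=\beta^{-1}$ lies in the maximal ideal, $Y=uJ^{-1}Y'$, and $Y'$ is invertible. In that case
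\[
D_\nu\doteq u^2\qquad\text{and}\qquad\loc_v\mathbf z_\nu\in uH_v .
\]
The localization of $\rH^1(K_v,U_\Lambda^+)$ is a saturated submodule of $H_v$, since $\rH^0(K_v,V^-\otimes\xi^{-1})=0$. So $u$ divides $L_\nu$ by Theorem~\ref{ERL}.
\end{proof}

\subsection{Auxiliary primes}\label{aux}
Let $\ell\nmid Nc$ be a split prime with $\ell\equiv1\pmod{p^n}$. The group $\Gal(K[\ell]/K[1])$ is cyclic of order $\ell-1$, and it is the inertia group of both primes above $\ell$. Composing the $h$-th power map with a surjection from this group to $\Z/p^n$ gives a character
\[
\eta_\ell\colon\Gal(K[\ell]/K)\to\Z/p^n .
\]
We choose the surjection so that, for both primes $w\mid\ell$,
\begin{equation}\label{symbol}
\inv_w(\eta_\ell\cup\kappa)=h\,\kappa(\Fr_w)\qquad\text{for all }\kappa\in\rH^1_\nr(K_w,\Z/p^n(1)).
\end{equation}
Local duality allows this at one of them. It then holds at the other, since $\tau$ acts by $-1$ on both $\eta_\ell$ and $\Z_p(1)$.

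Given distinct primes $\ell_1,\dots,\ell_s$ of this kind, let $Q_n$ be the set of primes above them, and put
\[
R=\Lambda\llbracket t_1,\dots,t_s\rrbracket,\qquad R_n=R/\bigl((1+t_k)^{p^n}-1\bigr)_k=\Lambda[(\Z/p^n)^s].
\]
Equip $R_n$ with the character $\Psi_n=\Psi\prod_k(1+t_k)^{-\eta_{\ell_k}}$. Let $\mathbf D_n=D^{Q_n}(U,R_n)$, and let $\mathbf L_n\in R_n^\nr$ be the image of $\sL_{f,c\ell_1\cdots\ell_s}$ under $\nu\Psi_n$.

For $\ell=\ell_k=w\bar w$ and $\gamma=(\nu\Psi)(\Fr_w)$, we have
\[
P_w(U)P_{\bar w}(U)\equiv(\ell^{1-r}a_\ell-\gamma-\gamma^{-1})^2\pmod{p^n}.
\]
Put $\mathbf P_n=\prod_{w\in Q_n}P_w(U)$. By \eqref{euler} and Lemma~\ref{hecke}(2), after multiplying $\mathbf L_n$ by a unit,
\begin{equation}\label{bottom}
\mathbf D_n|_{t=0}\doteq\mathbf P_nD_\nu,\qquad \mathbf L_n^2|_{t=0}\equiv\mathbf P_nL_\nu^2\pmod{p^n}.
\end{equation}
Since $\lambda(\mathbf P_nD_\nu)<\infty$, we may take $\mathbf D_n$ to be a distinguished polynomial of that degree in $X$ over $\cO[(\Z/p^n)^s]$.

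Put $\delta=\prod_k((1+t_k)^h-1)$. A character $\nu'$ of $(\Z/p^n)^s$ defines a map $R_n\to\Lambda$. We also view $\nu'$ as the twist for which this map sends $\Psi_n$ to $\nu'\Psi$. Call $\nu'$ \emph{primitive} if $\nu'(\delta)\ne0$.

\begin{lemma}\label{division}
If $\nu'$ is primitive, then $\nu'(\mathbf D_n)\doteq D_{\nu\nu'}$ and $\nu'(\mathbf L_n)\doteq L_{\nu\nu'}$. If $Z\in R_n^\nr$ and $D_{\nu\nu'}$ divides $\nu'(Z)$ for all primitive $\nu'$, then $\delta$ kills the remainder of $Z$ upon Weierstrass division by $\mathbf D_n$.
\end{lemma}

\begin{proof}
A primitive $\nu'$ is ramified at all of $Q_n$. So $\nu\nu'$ has conductor $c\ell_1\cdots\ell_s$, and its Euler factors in \eqref{euler} at $Q_n$ are $1$. This gives the first claim. Weierstrass division commutes with specialization, so $\delta$ times the remainder vanishes at every character of $(\Z/p^n)^s$. It is therefore zero.
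\end{proof}

\subsection{The choice of Frobenius elements}
Until the end of \S\ref{patching}, fix $\alpha$ such that $\xi=\nu\alpha\ne1$ and $m=\dim\cS_0(\xi)\geq1$.

Choose cocycles $x_0,\dots,x_{m+1}$ on $G_S$ giving a basis of $\cS(\xi)$, such that $x_1,\dots,x_m$ give a basis of $\cS_0(\xi)$. Put $y_j=\tau x_j$. For $1\le i\le m$ and $0\le j\le m+1$, the class of $x_i\cup y_j$ in $\rH^2(G_S,F(1))$ is locally trivial everywhere. It is therefore zero, and we can write
\[
x_i\cup y_j=d\omega_{ij}
\]
with a continuous cochain $\omega_{ij}$. After scaling, the $x_i$, $y_j$ and $\omega_{ij}$ are integral, and the integral classes of the $x_i$ and $y_j$ are unramified outside $p$.

Let $G^1\subset G_S$ be the kernel of $\chi$. Call $\sigma\in G^1$ \emph{admissible} if it is nontrivial in $\Gamma$ and $\sigma-1$ is invertible on $W$. Then $\sigma-1$ is also invertible on the dual space $W'$, so $\sigma^\tau$ is admissible too. Define $m\times(m+2)$ matrices
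\[
B^0(\sigma)_{ij}=\bigl\langle(\sigma-1)^{-1}x_i(\sigma),\,y_j(\sigma)\bigr\rangle-\omega_{ij}(\sigma),\qquad B(\sigma)=B^0(\sigma)+B^0(\sigma^\tau).
\]

For each admissible $\sigma$, choose by Chebotarev's theorem split primes $\ell_n(\sigma)=w_n\bar w_n\equiv1\pmod{p^n}$, with Frobenius elements $\Fr_{w_n}\to\sigma$ in $G_S$. We take $\Fr_{\bar w_n}=\Fr_{w_n}^\tau$. We may pass to subsequences, renumbering and reducing the characters $\eta_\ell$ accordingly. So we may assume that the limit
\[
e(\sigma)=\lim_n\bigl(\eta_{\ell_n(\sigma)}(\Fr_w)\bigr)_{w\in S}\in\Z_p^S
\]
exists.

\begin{lemma}\label{span}
Let $E$ consist of rows $1,\dots,m$ of an alternating matrix indexed by $0,\dots,m+1$. Then $(E,0)$ lies in the $F$-span of the pairs $(B(\sigma),e(\sigma))$.
\end{lemma}

\begin{proof}
The representation $V$ of $G_\Q$ is absolutely irreducible \cite{Rib}. The group $G_K$ has the same image, because $K$ is ramified at a prime where $V$ is not. So $W$ and $W'$ are absolutely irreducible. They are not isomorphic: $\xi\ne1$ has pro-$p$ image, so $\xi^4\ne1$ and their determinants differ.

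\emph{Step 1: the values of the cocycles.} Let $G^0\subset G^1$ be the kernel of $G_S$ acting on $V\oplus\xi$. The $p$-adic Lie group $G_S/G^0$ has a faithful semisimple representation, so its Lie algebra is reductive. This algebra acts semisimply on $W$ and $W'$, and without invariants by Lemma~\ref{local}. Hence $\rH^1(G_S/G^0,W)=\rH^1(G_S/G^0,W')=0$, by \cite[V.2.4.10]{Laz} and \cite[Theorem~10]{HS}. So the restrictions of the $x_i$ to $G^0$ are linearly independent, as are those of the $y_j$. By Schur's lemma, the image of the $G_S$-equivariant homomorphism
\begin{equation}\label{values}
G^0\to W^{m+2}\oplus W'^{\,m+2},\qquad g\mapsto\bigl((x_i(g))_i,(y_j(g))_j\bigr)
\end{equation}
spans the target.

\emph{Step 2: an element with invertible logarithm.} Take $g_1$ in the inertia group at $v$ whose eigenvalues on $V$ have a ratio $\rho$ of infinite order, and diagonalize it. A group is not the union of two proper subgroups, so some $g_2\in G_S$ is neither upper nor lower triangular. The trace of the commutator $[g_1^k,g_2]$ is then $2+C(\rho^k+\rho^{-k}-2)$ with $C\ne0$, which takes infinitely many values.

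Only finitely many roots of unity have degree at most $2$ over $F$. So one of these commutators has no root of unity as an eigenvalue on $W$, and this property is open in $G^1$. Since $G^1$ surjects onto $\Gamma$, some $\sigma_0\in G^1$ has this property and is nontrivial in $\Gamma$. Replace $\sigma_0$ by its pro-$p$ part. Then $\sigma_0^{p^k}\to1$, and $\Theta=\log(\sigma_0|W)$ is invertible. The logarithm on $W'$ is minus the adjoint of $\Theta$.

\emph{Step 3: a limit.} For $g\in G^0$, the elements $\sigma_k=\sigma_0^{p^k}g$ are admissible for large $k$ and tend to $g$. On $W$ we have $p^k(\sigma_k-1)^{-1}\to\Theta^{-1}$. The identity $\langle\tau a,\tau b\rangle=\langle b,a\rangle$ gives
\[
\bigl\langle(\sigma^\tau-1)^{-1}x_i(\sigma^\tau),\,y_j(\sigma^\tau)\bigr\rangle=\bigl\langle x_j(\sigma),\,(\sigma-1)^{-1}y_i(\sigma)\bigr\rangle .
\]
The functions $e$ and $\omega_{ij}$ are bounded. Hence $p^ke(\sigma_k)\to0$ and
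\begin{equation}\label{limit}
p^kB(\sigma_k)_{ij}\to\langle\Theta^{-1}x_i(g),y_j(g)\rangle-\langle\Theta^{-1}x_j(g),y_i(g)\rangle .
\end{equation}
The span in the lemma is closed, so it contains these limits.

The right side of \eqref{limit} is a homogeneous quadratic function of the vector \eqref{values}. A quadratic form that vanishes on a spanning additive subgroup is zero. By Step 1, the span therefore contains $(E,0)$ for every value $E$ of this function on $W^{m+2}\oplus W'^{\,m+2}$. Taking one nonzero component in $W^{m+2}$ and one in $W'^{\,m+2}$ gives the elementary alternating matrices.
\end{proof}

\begin{corollary}\label{pencil}
There are admissible $\sigma_1,\dots,\sigma_s$ and vectors $b^0,b^1\in F^s$ with the following property. For every nonzero $(\zeta_0,\zeta_1)\in\overline F^2$, the vector $b=\zeta_0b^0+\zeta_1b^1$ satisfies
\begin{equation}\label{good}
\sum_kb_k\,e(\sigma_k)=0\qquad\text{and}\qquad\operatorname{rank}\sum_kb_kB(\sigma_k)=m .
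\end{equation}
\end{corollary}

\begin{proof}
Apply Lemma~\ref{span} to the alternating tridiagonal matrices with superdiagonal $(\zeta_0,\zeta_1,\zeta_0,\dots)$. Suppose that rows $1,\dots,m$ of such a matrix satisfy a nontrivial linear relation. Choose a parity that occurs among the indices of the rows involved, and let $i$ and $i'$ be the largest and smallest such indices of that parity. Columns $i+1$ and $i'-1$ then give $\zeta_0=\zeta_1=0$.
\end{proof}

\subsection{Patching}\label{patching}
Fix $\sigma_1,\dots,\sigma_s$ as in Corollary~\ref{pencil}. For each $n$, apply \S\ref{aux} to the primes $\ell_n(\sigma_1),\dots,\ell_n(\sigma_s)$, which we may assume distinct. The $\mathbf P_n$ converge in $\Lambda$ to
\[
\mathbf P=\prod_k\det\bigl(1-\Psi(\sigma_k)^{-1}\sigma_k\mid U\bigr)\det\bigl(1-\Psi(\sigma_k)\sigma_k^\tau\mid U\bigr).
\]
This is nonzero modulo $\pi$, because the $\sigma_k$ are nontrivial in $\Gamma$. So the degree $d$ of $\mathbf D_n$ is constant for large $n$.

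Let $A_n$ be the differential from degree $1$ to degree $2$ in the minimal model of $C_{v,\bar v}^{Q_n}(U,R_n)$. By Lemma~\ref{square}, its kernel computes $\rH^1$ after any base change. Its size is bounded, since each of the $2s$ primes of $Q_n$ changes the residual cohomology by a bounded amount. Lift $A_n$ and $\mathbf D_n$ to the compact ring $R$. After passing to a subsequence, they converge to a matrix $A$ and an element $\mathbf D$. By a \emph{maximal minor} we mean one that uses all the columns.

\begin{lemma}\label{obstruction}
Let $b\in\cO^s$ satisfy \eqref{good}. Map $R$ to $\cO[\epsilon]$, where $\epsilon^2=0$, by $\alpha$ on $\Lambda$ and $t_k\mapsto b_k\epsilon$. If the image of $A$ kills a vector $u+\epsilon u'$, then $u=0$.
\end{lemma}

\begin{proof}
Suppose that $u\ne0$. We first attach a nonzero Selmer class to $u$.

Write $A_n(\alpha)$ for the specialization at $\alpha$ and $t=0$. For large $n$ and $w\in Q_n$, admissibility shows that the map \eqref{cone} at $\alpha$ is injective, with cokernel of bounded order. Hence $\ker A_n(\alpha)$ is identified with a fixed lattice in $\cS_0(\xi)$, and the torsion of $\operatorname{coker}A_n(\alpha)$ has bounded order. Since $A_n(\alpha)u\to0$, the Smith normal form gives vectors $u_n\in\ker A_n(\alpha)$ with $u_n\to u$. They are not divisible by arbitrarily high powers of $p$. So, along a subsequence, their classes converge to a nonzero $x\in\cS_0(\xi)$.

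Fix $M\geq1$, let $n$ be large in this subsequence, and put $\eta=\sum_kb_k\eta_{\ell_n(\sigma_k)}$ modulo $p^M$. Then $u_n+\epsilon u'$ is killed by $A_n$ over $\cO[\epsilon]/p^M$. Thus $x$ modulo $p^M$ lifts to a Selmer class for the module
\[
\bigl(T\otimes\xi^{-1}(1+\epsilon\eta)\bigr)/p^M .
\]
For $w\in Q_n$, the local $\rH^1$ of this module is killed by a power of $p$ independent of $n$ and $M$, again by admissibility. After multiplying $x$ by a fixed power of $p$, we may therefore assume two things: the lifts are locally trivial at $Q_n$, and $x=\sum_{i=1}^m\beta_ix_i$ with $\beta_i\in\cO$.

On cochains of this module the differential is $d+\epsilon\,\eta\cup(-)$. So the lift is a cocycle $x+\epsilon x'$ with $dx'=-\eta\cup x$. Fix $j$ and put $\omega=\sum_i\beta_i\omega_{ij}$, so that $d\omega=x\cup y_j$. Then
\[
\Omega=x'\cup y_j-\eta\cup\omega
\]
is a $2$-cocycle on $G_{S\cup Q_n}$ with values in $(\cO/p^M)(1)$. We compute its local invariants.

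Let $w\in S$. By the first condition in \eqref{good}, $\eta$ vanishes on $G_{K_w}$ for large $n$. So $x'$ is a local cocycle. Its class is trivial if $w\mid p$ and unramified otherwise. In both cases $\inv_w\Omega=0$.

Let $w\mid\ell_n(\sigma_k)$. Local triviality means that $x=dz$ and $x'=dz'+\eta\cup z$ on $G_{K_w}$, for some $0$-cochains $z,z'$. Hence
\[
\Omega=d(z'\cup y_j)+\eta\cup(z\cup y_j-\omega),
\]
and $z\cup y_j-\omega$ is an unramified cocycle. Only the $k$-th summand of $\eta$ is ramified at $w$. So \eqref{symbol} gives
\[
\inv_w\Omega=h\,b_k\bigl(\langle z,y_j(\Fr_w)\rangle-\omega(\Fr_w)\bigr),\qquad\text{where }(\Fr_w-1)z\equiv x(\Fr_w)\bmod p^M .
\]

The invariants sum to zero. Letting $n\to\infty$ and then $M\to\infty$, we obtain
\[
\sum_i\beta_i\sum_kb_kB(\sigma_k)_{ij}=0\qquad\text{for all }j.
\]
As the $\beta_i$ are not all zero, this contradicts the second condition in \eqref{good}.
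\end{proof}

Let $\widehat R=F\llbracket X-\alpha(X),t_1,\dots,t_s\rrbracket$ be the completed local ring of $R$ at $(\alpha,t=0)$. It is a unique factorization domain.

\begin{corollary}\label{coprime}
The maximal minors of $A$ have no common factor in $\widehat R$.
\end{corollary}

\begin{proof}
Row and column operations over $\widehat R$ turn $A$ into the direct sum of an identity matrix and a matrix $A'$ with entries in the maximal ideal. Let $A'_1$ be the linear part of $A'$. Lemma~\ref{obstruction}, applied over finite extensions of $F$, shows that $A'_1$ is injective at $X=\alpha(X)$, $t=\zeta_0b^0+\zeta_1b^1$, for every nonzero $(\zeta_0,\zeta_1)\in\overline F^2$.

Suppose that a prime element divides all maximal minors of $A'$. Its homogeneous part of lowest degree then divides all maximal minors of $A_1'$. But a form of positive degree vanishes at some nonzero $(\zeta_0,\zeta_1)$. This is a contradiction.
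\end{proof}

\begin{proposition}\label{nontrivial}
For every twist $\nu$ and every character $\alpha$ of $\Gamma$ with $\nu\alpha\ne1$, one has $\ord_\alpha D_\nu\le2\ord_\alpha L_\nu$.
\end{proposition}

\begin{proof}
By Proposition~\ref{easy} we may assume $m\geq1$ and use the construction above. Let $\Delta=\lim\Delta_n$ be a maximal minor of $A$, where $\Delta_n$ is the same minor of $A_n$. We claim that
\begin{equation}\label{finite}
\mathbf D_n\mid\delta\,\Delta_n^d\,\mathbf L_n^2\qquad\text{in }R_n^\nr .
\end{equation}
By Lemma~\ref{division}, it suffices to show that $D_{\nu\nu'}$ divides $\nu'(\Delta_n)^dL_{\nu\nu'}^2$ for primitive $\nu'$. Up to a unit, $D_{\nu\nu'}$ is a distinguished polynomial of degree $d$, so we may check this at each of its zeros $\alpha'$. If $\nu'(\Delta_n)$ vanishes at $\alpha'$, there is nothing to prove. Otherwise $A_n$ is injective at $(\nu',\alpha')$. Its kernel there contains $\cS_0(\nu\nu'\alpha')$, so Proposition~\ref{easy} applies. This proves \eqref{finite}.

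The ring $\cO^\nr$ is not compact, so before taking limits we apply an $\cO$-linear map $\vartheta\colon\cO^\nr\to\cO$ to the coefficients. This gives $\mathbf D_n\mid\delta\Delta_n^d\,\vartheta(\mathbf L_n^2)$ in $R_n$. Lift $\vartheta(\mathbf L_n^2)$ and the quotient to $R$, and pass to a convergent subsequence. The kernels of $R\to R_n$ shrink to zero. Using \eqref{bottom}, we obtain $Z\in R$ with
\[
\mathbf D\mid\delta\Delta^dZ\ \text{ for all }\Delta,\qquad Z|_{t=0}=\mathbf P\,\vartheta(L_\nu^2),\qquad\mathbf D|_{t=0}\doteq\mathbf PD_\nu\ne0 .
\]
In $\widehat R$ we have $\delta\doteq t_1\cdots t_s$, which is prime to $\mathbf D$. By Corollary~\ref{coprime}, $\mathbf D$ divides $Z$ in $\widehat R$. Setting $t=0$ gives $\ord_\alpha D_\nu\le\ord_\alpha\vartheta(L_\nu^2)$. The maps $\vartheta$ separate the points of $\cO^\nr$ and commute with Taylor expansion at $\alpha$, so the proposition follows.
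\end{proof}

\subsection{The trivial character and the end of the proof}

\begin{proposition}\label{divides}
The element $D_{\mathbf 1}$ divides $L_{\mathbf 1}^2$ in $\Lambda^\nr$.
\end{proposition}

\begin{proof}
Let $p^a$ be the $p$-part of $h$, and let $n>a$. Apply \S\ref{aux} with $\nu=\mathbf 1$ and a single split prime $\ell\equiv1\pmod{p^n}$ not dividing $N$. A primitive $\nu'$ is ramified at $\ell$, so $\nu'\alpha\ne1$ for every $\alpha$. By Proposition~\ref{nontrivial} and the finiteness of $\lambda(D_{\nu'})$, the element $D_{\nu'}$ divides $L_{\nu'}^2$.

By Lemma~\ref{division}, the remainder of $\mathbf L_n^2$ modulo $\mathbf D_n$ is killed by $(1+t_1)^h-1$. It is therefore a multiple of the norm element of the subgroup generated by $(1+t_1)^h$, which has order $p^{n-a}$. So its value at $t=0$ is divisible by $p^{n-a}$. By \eqref{bottom},
\[
\mathbf P_nL_{\mathbf 1}^2\in(\mathbf P_nD_{\mathbf 1},\,p^{n-a}).
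\]
As $\mathbf P_n$ is nonzero modulo $\pi$, it is not a zero divisor in $\Lambda^\nr/p^{n-a}$. Hence $L_{\mathbf 1}^2\in(D_{\mathbf 1},p^{n-a})$ for all $n$. Krull's intersection theorem completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Proposition~\ref{alginv}, $\fX_f$ is torsion with characteristic ideal $(D_{\mathbf 1})$. By Proposition~\ref{divides}, $\cL_f=uD_{\mathbf 1}$ for some $u\in\Lambda^\nr$. By Proposition~\ref{aninv}, $\lambda(u)=0$, so $u$ is a unit.
\end{proof}

\begin{thebibliography}{CGLS22}

\bibitem[BDP13]{BDP} M.~Bertolini, H.~Darmon and K.~Prasanna, \emph{Generalized Heegner cycles and $p$-adic Rankin $L$-series}, Duke Math. J. \textbf{162} (2013).

\bibitem[BCG+20]{BCG} F.~Bleher, T.~Chinburg, R.~Greenberg, M.~Kakde, G.~Pappas, R.~Sharifi and M.~Taylor, \emph{Higher Chern classes in Iwasawa theory}, Amer. J. Math. \textbf{142} (2020); arXiv:1512.00273.

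\bibitem[CGLS22]{CGLS} F.~Castella, G.~Grossi, J.~Lee and C.~Skinner, \emph{On the anticyclotomic Iwasawa theory of rational elliptic curves at Eisenstein primes}, Invent. Math. \textbf{227} (2022).

\bibitem[CGS25]{CGS} F.~Castella, G.~Grossi and C.~Skinner, \emph{Mazur's main conjecture at Eisenstein primes}, Math. Ann. \textbf{393} (2025).

\bibitem[CH18]{CH} F.~Castella and M.-L.~Hsieh, \emph{Heegner cycles and $p$-adic $L$-functions}, Math. Ann. \textbf{370} (2018).

\bibitem[dS87]{dS} E.~de Shalit, \emph{Iwasawa theory of elliptic curves with complex multiplication}, Academic Press, 1987.

\bibitem[GV00]{GV} R.~Greenberg and V.~Vatsal, \emph{On the Iwasawa invariants of elliptic curves}, Invent. Math. \textbf{142} (2000).

\bibitem[Hid10]{Hida} H.~Hida, \emph{The Iwasawa $\mu$-invariant of $p$-adic Hecke $L$-functions}, Ann. of Math. \textbf{172} (2010).

\bibitem[HS53]{HS} G.~Hochschild and J.-P.~Serre, \emph{Cohomology of Lie algebras}, Ann. of Math. \textbf{57} (1953).

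\bibitem[How04]{How} B.~Howard, \emph{The Heegner point Kolyvagin system}, Compos. Math. \textbf{140} (2004).

\bibitem[KY24]{KY} T.~Keller and M.~Yin, \emph{On the anticyclotomic Iwasawa theory of newforms at Eisenstein primes of semistable reduction}, arXiv:2402.12781.

\bibitem[KO20]{KO} S.~Kobayashi and K.~Ota, \emph{Anticyclotomic main conjecture for modular forms and integral Perrin-Riou twists}, Adv. Stud. Pure Math. \textbf{86} (2020).

\bibitem[Kri16]{Kriz} D.~Kriz, \emph{Generalized Heegner cycles at Eisenstein primes and the Katz $p$-adic $L$-function}, Algebra Number Theory \textbf{10} (2016).

\bibitem[Laz65]{Laz} M.~Lazard, \emph{Groupes analytiques $p$-adiques}, Publ. Math. IH\'ES \textbf{26} (1965).

\bibitem[LV19]{LV} M.~Longo and S.~Vigni, \emph{Kolyvagin systems and Iwasawa theory of generalized Heegner cycles}, Kyoto J. Math. \textbf{59} (2019).

\bibitem[MT87]{MT} B.~Mazur and J.~Tate, \emph{Refined conjectures of the ``Birch and Swinnerton-Dyer type''}, Duke Math. J. \textbf{54} (1987).

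\bibitem[Nek06]{Nek} J.~Nekov\'a\v r, \emph{Selmer complexes}, Ast\'erisque \textbf{310} (2006).

\bibitem[Rib77]{Rib} K.~Ribet, \emph{Galois representations attached to eigenforms with Nebentypus}, Lecture Notes in Math. \textbf{601}, Springer, 1977.

\bibitem[Rub91]{Ru91} K.~Rubin, \emph{The ``main conjectures'' of Iwasawa theory for imaginary quadratic fields}, Invent. Math. \textbf{103} (1991).

\bibitem[Rub94]{Ru94} K.~Rubin, \emph{More ``main conjectures'' for imaginary quadratic fields}, CRM Proc. Lecture Notes \textbf{4}, Amer. Math. Soc., 1994.

\bibitem[Swe20]{Swe} N.~Sweeting, \emph{Kolyvagin's conjecture, bipartite Euler systems, and higher congruences of modular forms}, arXiv:2012.11771.

\bibitem[TW95]{TW} R.~Taylor and A.~Wiles, \emph{Ring-theoretic properties of certain Hecke algebras}, Ann. of Math. \textbf{141} (1995).

\bibitem[UK26]{UK} \emph{The Heegner point ultra-Kolyvagin system}, preprint, arXiv:2612.20947.

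\bibitem[Xu26]{Xu} R.~Xu, \emph{Higher-rank Euler system arguments without big-image hypotheses}, arXiv:2612.43967.

\end{thebibliography}
\end{document}
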